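\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\newtheorem*{lwconjecture}{Conjecture}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem*{introA}{Theorem \ref{thm:A}}
\newtheorem*{introB}{Theorem \ref{thm:B}}

\newcommand{\ess}{\operatorname{ess}}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\p}[1]{\par\medskip\noindent\textbf{#1.}}

\begin{document}

\title{The relative hyperbolicity of one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
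We prove a conjecture of Louder and Wilton: a one-relator group whose relator has primitivity rank two is hyperbolic relative to its two-generator peripheral subgroup. We also prove that all finitely generated subgroups of such a group are relatively quasiconvex. It follows that every finitely generated one-relator group is either hyperbolic or hyperbolic relative to a single two-generator, one-relator subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The Spelling Theorem of B.~B.~Newman \cite{New68} implies that the group $\langle X;R^n\rangle$ is hyperbolic whenever $X$ is finite and $n>1$. For $n=1$ this fails badly, as is shown by the Baumslag--Solitar groups and by Baumslag's non-cyclic group whose finite quotients are all cyclic \cite{Bau69}. These examples have two generators. In this paper we show that, in any one-relator group, the failure of hyperbolicity is confined to one two-generator subgroup and its conjugates.

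\p{One-relator groups}
Let $F$ be the free group on a finite set $X$, let $1\neq R\in F$, and let $G=\langle X;R\rangle$. Puder's \emph{primitivity rank} $\pi(R)$ is the least rank of a subgroup of $F$ which contains $R$ as an imprimitive element, and is $\infty$ if there is no such subgroup \cite{Pud14}. Thus $\pi(R)=1$ exactly when $R$ is a proper power. Linton proved that $G$ is hyperbolic if $\pi(R)>2$ \cite{Lin25a}, and later that $G$ is hyperbolic and locally quasiconvex if and only if $\pi(R)\neq2$ \cite{Lin25b}.

This leaves the case $\pi(R)=2$. Here Louder and Wilton found a two-generator, one-relator subgroup $P\leq G$, the \emph{peripheral subgroup}, which contains a conjugate of every non-free two-generator subgroup of $G$ \cite[Corollary~1.10]{LW22}.

\p{Main results}
Louder and Wilton proposed the following \cite[Conjecture~1.12]{LW22}.

\begin{lwconjecture}[Louder--Wilton]
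If $\pi(R)=2$ then $G$ is hyperbolic relative to $P$.
\end{lwconjecture}

Our main result proves this conjecture. A more precise form is given in Section~\ref{sec:main}.

\begin{introA}
Assume that $G=\langle X;R\rangle$ with $\pi(R)=2$. Then $G$ is hyperbolic relative to its peripheral subgroup $P$.
\end{introA}

The same method controls all finitely generated subgroups.

\begin{introB}
Assume that $G=\langle X;R\rangle$ with $\pi(R)=2$. Then every finitely generated subgroup of $G$ is quasiconvex relative to $P$.
\end{introB}

Corollary~\ref{cor:consequences} lists some consequences. For example, $P$ is an isomorphism invariant of $G$, a point left open in \cite{LW22}, and $G$ has the Howson property if and only if $P$ does.

\p{The theorems and earlier work}
Linton reduced Gersten's conjecture, that one-relator groups without Baumslag--Solitar subgroups are hyperbolic, to the two-generator case \cite{Lin24}. A proof of Gersten's conjecture has recently been announced \cite{OAI26}. These results identify the hyperbolic one-relator groups, and we do not use them. The closest predecessor of Theorems~\ref{thm:A} and~\ref{thm:B} is Linton's theorem that finitely generated mapping tori of free groups are relatively hyperbolic and locally relatively quasiconvex, with respect to their maximal mapping tori of finitely generated free groups \cite{Lin25b}. The groups it covers are residually finite. Our theorems place no condition on $P$, which can be any torsion-free, non-free, two-generator one-relator group.

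We do not know if residual finiteness also reduces to two generators.

\begin{question}
If $\pi(R)=2$ and $P$ is residually finite, must $G$ be residually finite?
\end{question}

\p{The method}
Our method has a parallel in Logan's work on JSJ-decompositions \cite{Log16}. He confines the exceptional behaviour of $\langle X;R^n\rangle$, namely its torsion, to one non-elementary vertex group by comparing this group with $\langle X;R\rangle$. We make the comparison in the other direction. A van Kampen diagram over $G$ may have long boundary arcs in cosets of $P$, and we would like to cap these off with finite covers of the complex of $P$, which have Euler characteristic zero. Suitable covers need not exist. However, they do exist once $R$ is replaced by a power $R^n$. This is the key step in Lemma~\ref{lem:closed}.

The ideas we borrow are as follows. The capped-off complexes are controlled by Louder and Wilton's dependence theorem \cite{LW22}. We make this control uniform by linear programming, as they did for $\pi(R)>2$ \cite{LW24}. The resulting estimate counts the cells in the image of a diagram, without multiplicity, and so gives an isoperimetric inequality only for chains modulo~$2$. That such an inequality forces a finitely presented group to be hyperbolic is due to Kielak and Kropholler \cite{KK21}, following Gersten \cite{Ger96}. Its connection with fineness follows Mart\'inez-Pedroza's treatment of integral chains \cite{MP16}. We prove the versions we need.

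\p{Overview of the paper}
Section~\ref{sec:relhyp} defines relative hyperbolicity and relative quasiconvexity, and Section~\ref{sec:peripheral} recalls the results of Louder and Wilton which we use. In Section~\ref{sec:curvature} we prove a curvature estimate, Lemma~\ref{lem:uniform}. In Section~\ref{sec:main} we turn this estimate into the Principal Lemma, Lemma~\ref{lem:principal}, and deduce Theorem~\ref{thm:A}. In Section~\ref{sec:subgroups} we apply the Principal Lemma again to prove Theorem~\ref{thm:B}. Section~\ref{sec:examples} contains examples.

\section{Relative hyperbolicity: motivation and definition}
\label{sec:relhyp}

Informally, $G$ is hyperbolic relative to $P$ if its Cayley graph is negatively curved away from the cosets of $P$, and distinct cosets do not stay close for long. Many questions about $G$ then reduce to questions about $P$ \cite{Osi06} \cite{Hru10}. In this section we give the definitions, and a criterion for hyperbolicity which we apply in Section~\ref{sec:main}.

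\p{The definitions}
A graph is \emph{fine} if, for each $\ell$, each edge lies in only finitely many circuits (embedded loops) of length $\ell$. Let $P$ be an infinite, finitely generated subgroup of $G$. Following Bowditch \cite{Bow12}, $G$ is \emph{hyperbolic relative to $P$} if it acts on a connected, fine, hyperbolic graph with finitely many orbits of edges and finite edge stabilisers, so that the infinite vertex stabilisers are the conjugates of $P$. We allow loops and multiple edges, as these can be removed by subdivision. Two vertices of a fine graph are joined by only finitely many geodesics, so the stabilisers of distinct vertices have finite intersection.

A subgroup $H\leq G$ is \emph{quasiconvex relative to $P$} if such a graph has a non-empty, connected, $H$-invariant subgraph which is quasi-isometrically embedded and has finitely many $H$-orbits of edges. Mart\'inez-Pedroza and Wise proved that this agrees with the other standard definitions \cite{MPW11}.

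\p{A criterion for hyperbolicity}
The following criterion is due to Bonk \cite{Bon96}. We include the short argument for graphs.

\begin{proposition}[Bonk, 1996]
\label{prop:bonk}
Let $\phi$ be a non-decreasing function with $\phi(\ell)/\ell\to0$. Suppose that in a connected graph, whenever a geodesic and an edge path of length $\ell$ have the same endpoints, every vertex of the geodesic lies within $\phi(\ell)$ of the path. Then the graph is hyperbolic.
\end{proposition}

\begin{proof}
Call an edge path \emph{efficient} if the length of each subpath is at most three times the distance between its endpoints. Let $\alpha$ be efficient, let $\beta$ be a geodesic with the same endpoints, and let $p$ be a vertex of $\beta$ at maximal distance $r$ from $\alpha$. On each side of $p$ take the vertex of $\beta$ at distance $2r$ from $p$, or the endpoint of $\beta$ if that is nearer. Join these two vertices to $\alpha$ by shortest paths, and then to each other along $\alpha$. This path has length at most $20r$ and stays at distance at least $r$ from $p$. So $r\leq\phi(20r)$, and $r$ is bounded by a constant $r_0$.

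Nearest points in $\alpha$ to consecutive vertices of $\beta$ bound subpaths of length at most $6r_0+3$, and these subpaths cover $\alpha$. Hence $\alpha$ and $\beta$ are at bounded Hausdorff distance. Finally, in a geodesic triangle $xyz$ let $p$ be a vertex of $[x,y]$ nearest to $z$. The paths $[z,p]\cup[p,x]$ and $[z,p]\cup[p,y]$ are efficient, so the triangle is uniformly slim.
\end{proof}

\section{The peripheral subgroups of one-relator groups}
\label{sec:peripheral}

This section fixes notation and states the two known results on which our proofs depend, Propositions~\ref{prop:Q} and~\ref{prop:dependence}. From now on $G=\langle X;R\rangle$, where $X$ is finite, $R$ is cyclically reduced and $\pi(R)=2$. In particular $R$ is not a proper power, so $G$ is torsion-free \cite{KMS60}.

\p{The subgroup \boldmath{$Q$}}
The first result defines $P$; see \cite[Corollary~1.10 and Section~6]{LW22}.

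\begin{proposition}[Louder--Wilton, 2022]
\label{prop:Q}
Among the rank-two subgroups of $F$ which contain $R$ as an imprimitive element there is one, $Q$, which contains all the others. The natural map $Q/\ncl{R}\to G$ is injective. Its image $P$ is not free, and every two-generator subgroup of $G$ is free or conjugate into $P$.
\end{proposition}

\p{Graphs}
Our graphs are oriented, with incidence maps $\iota$ and $\tau$. Let $\Omega$ be the rose with edge set $X$. A \emph{graph over $\Omega$} is a graph whose edges are labelled by $X$, and morphisms between such graphs preserve labels and orientations. A graph over $\Omega$ is \emph{immersed} if each vertex has at most one outgoing and at most one incoming edge with each label. A finite connected graph over $\Omega$ can be folded to an immersed graph, and folding is surjective on fundamental groups \cite{Sta83}.

Let $S$ be the based circle over $\Omega$ which reads $R$, and let $\Theta$ be the core of the covering space of $\Omega$ corresponding to $Q$. Both are immersed, and $\chi(\Theta)=-1$. As $R\in Q$ is cyclically reduced there is a based morphism $q\colon S\to\Theta$.

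\begin{lemma}
\label{lem:twice}
Every edge of $\Theta$ has at least two preimages under $q$.
\end{lemma}

\begin{proof}
A proper connected subgraph of $\Theta$ has rank at most one. So if $q$ missed an edge then $R$, not being a proper power, would generate a free factor of $Q$. If $q$ crossed an edge exactly once then again $R$ would be primitive in $Q$.
\end{proof}

\p{The dependence theorem}
The second result is the dependence theorem, in its form for branched maps without free faces \cite[Sections~2 and~3]{LW22}. The circles in its statement may read arbitrary positive powers of $R$. So it concerns the groups $\langle X;R^n\rangle$ as much as it concerns $G$.

\begin{proposition}[Louder--Wilton, 2022]
\label{prop:dependence}
Let $\Gamma$ be a finite connected graph over $\Omega$, let $C\to S$ be a possibly disconnected covering of finite degree $d\geq1$, and let $C\to\Gamma$ be a morphism. Assume that every edge of $\Gamma$ has at least two preimages in $C$, and that no two edges of $C$ have the same image in both $\Gamma$ and $S$. Let $W$ be the immersed graph obtained by folding the pushout of $\Gamma\leftarrow C\to S$. Then
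\[
\chi(\Gamma)+d\leq\chi(W)+1.
\]
\end{proposition}

\section{The curvature of decorated graphs}
\label{sec:curvature}

In this section we introduce decorated graphs. These record a complex over $G$, the parts of it which lie in chosen cosets of $P$, and the local patterns of a chain modulo~$2$. Lemma~\ref{lem:closed} bounds the curvature of a decorated graph without boundary, and Lemma~\ref{lem:uniform} turns this into an estimate for all decorated graphs.

\p{Sheets}
For a graph $\Gamma$ over $\Omega$ we form the fibre products $S_\Gamma=\Gamma\times_\Omega S$ and $\Theta_\Gamma=\Gamma\times_\Omega\Theta$, and again write $q\colon S_\Gamma\to\Theta_\Gamma$ for the induced map. The components of $\Theta_\Gamma$ are called \emph{sheets}. Let $U$ be a subgraph of $S_\Gamma$ (resp.\ $\Theta_\Gamma$), and let $y$ be a vertex or edge of $\Gamma$. We write $U_y$ for the fibre of $U$ over $y$, regarded as a set of vertices or edges of $S$ (resp.\ $\Theta$).

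A \emph{half-edge} at a vertex $v$ of $\Gamma$ is a pair $(e,\eta)$ with $\eta\in\{\iota,\tau\}$ and $\eta(e)=v$. For a set $A$ of vertices of $S$ or of $\Theta$, let $A|(e,\eta)$ be the set of edges $s$ which have the same label as $e$ and satisfy $\eta(s)\in A$. Then $U$ is a union of components if and only if $U_e=U_v|(e,\eta)$ for every vertex $v$ and every half-edge $(e,\eta)$ at $v$.

\p{Decorated graphs}
A \emph{decorated graph} $Y=(\Gamma,C,B,\cA)$ is a finite immersed graph $\Gamma$, not necessarily connected, with the following data.
\begin{enumerate}
\item A union $C$ of components of $S_\Gamma$, each of which is a circle.
\item A union $B$ of sheets, disjoint from $q(C)$.
\item For each vertex or edge $y$ of $\Gamma$ a set $\cA_y$ of subsets of $C_y$, such that $\cA_e=\{A|(e,\eta):A\in\cA_v\}$ whenever $(e,\eta)$ is a half-edge at $v$.
\end{enumerate}
Either of $B$ and $C$ may be empty. Write $\deg C$ for the degree of the covering $C\to S$. The \emph{curvature} of $Y$ is the integer
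\[
\kappa(Y)=\chi(\Gamma)-\chi(B)+\deg C.
\]
It is the sum over the vertices $v$ of $\Gamma$ of the numbers
\[
\kappa(v)=1-|B_v|-\frac12\sum_{(e,\eta)\text{ at }v}\bigl(1-|B_e|\bigr)+\frac{|C_v|}{|R|}.
\]

A vertex $v$ is \emph{good} if it satisfies the following conditions, and is \emph{bad} otherwise.
\begin{enumerate}
\item[(G1)] $C_v$ and $B_v$ are not both empty.
\item[(G2)] Every edge $e$ at $v$ has $B_e\neq\emptyset$ or $|C_e|\geq2$.
\item[(G3)] If $B_v=\emptyset$ then, for every edge $e$ at $v$, every member of $\cA_e$ has even cardinality.
\end{enumerate}
A vertex $v$ is \emph{mixed} if $|q(C_v)\cup B_v|\geq2$. It is \emph{essential} if it is mixed and, in addition, either $B_v\neq\emptyset$ or $\cA_v$ has a non-empty member. We write $\bad(Y)$ and $\ess(Y)$ for the numbers of bad and of essential vertices.

\p{Passing to powers of the relator}
In the next proof we enlarge $B$ to a finite cover $B^+$ of $\Theta$. The word $R$ need not lift to loops in $B^+$, but some power $R^n$ does. Thus the components of $B^+$ describe finite-index subgroups of the one-relator group with torsion $Q/\ncl{R^n}$, and we need no finite quotients of $P$.

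\begin{lemma}
\label{lem:closed}
Assume that $Y$ is a connected decorated graph all of whose vertices are good. Then $\kappa(Y)\leq0$. If $\kappa(Y)=0$ then $Y$ has no essential vertex.
\end{lemma}

\begin{proof}
The map $B\to\Theta$ is an immersion. By Stallings' form of Marshall Hall's theorem \cite{Sta83}, each component of $B$ embeds in a finite connected cover of $\Theta$. Let $B^+$ be the disjoint union of these covers, and let $C^+=B^+\times_\Theta S$. As $\chi(\Theta)=-1$, we have $\deg C^+=-\chi(B^+)$. Let $\Gamma'$ be the connected graph obtained by attaching $B^+$ to $\Gamma$ along the map $B\to\Gamma$, and let $C'=C\sqcup C^+$. Then $C'\neq\emptyset$ by (G1), and
\[
\chi(\Gamma')+\deg C'=\chi(\Gamma)-\chi(B)+\chi(B^+)+\deg C+\deg C^+=\kappa(Y).
\]

We check the hypotheses of Proposition~\ref{prop:dependence}. Every edge of $\Gamma'$ has at least two preimages in $C'$, by (G2) and Lemma~\ref{lem:twice}. Next, consider an edge of $C'$ with images $e$ in $\Gamma'$ and $s$ in $S$. If $e$ is not in $\Gamma$ then this is the edge $(e,s)$ of $C^+$. If $e$ is in $\Gamma$ and $(e,q(s))\in B$ then, as $q(C)\cap B=\emptyset$, it is the edge $((e,q(s)),s)$ of $C^+$. In the remaining case it is the edge $(e,s)$ of $C$. So it is determined by $e$ and $s$, as required.

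Therefore $\kappa(Y)\leq\chi(W)+1$, where $W$ is the folded pushout of $\Gamma'\leftarrow C'\to S$. The two hypotheses just checked imply that the immersion $S\to W$ crosses every edge at least twice. As $R$ is not a proper power, $W$ is not a circle, and so $\chi(W)\leq-1$. Hence $\kappa(Y)\leq0$.

Suppose that $\kappa(Y)=0$. Base $W$ at the image of the base point of $S$. Then $J=\pi_1(W)$ is a rank-two subgroup of $F$ containing $R$. We distinguish two cases.

Suppose first that $R$ is imprimitive in $J$. Then $J\leq Q$ by Proposition~\ref{prop:Q}, so $q$ factors as $S\to W\to\Theta$. Let $v$ be a vertex of $\Gamma$. As $q$ is surjective, every element of $q(C_v)\cup B_v$ has the form $q(s)$, where $s$ is the image in $S$ of a vertex of $C'$ lying over $v$. This element is therefore the image of $v$ under $\Gamma'\to W\to\Theta$. Hence $v$ is not mixed.

Suppose now that $R$ is primitive in $J$. We claim that $B=\emptyset$. If not, then $B^+\to\Theta$ is surjective. Given vertices or edges $s,s'$ of $S$ with $q(s)=q(s')$, choose $b\in B^+$ over $q(s)$. Then $(b,s)$ and $(b,s')$ have the same image in $\Gamma'$, so $s$ and $s'$ have the same image in $W$. Thus $S\to W$ factors through $\Theta$, and $Q\leq J$. But a primitive element of $J$ is primitive in every subgroup containing it. This contradiction proves the claim.

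It remains to show that no $\cA_v$ has a non-empty member. Suppose otherwise, and let $T$ be the universal cover of $\Gamma$. Start with a non-empty member of $\cA_v$ at a lift of $v$. By condition~(3) we can work outwards through the tree $T$, choosing compatible members of the sets $\cA_y$ at all its vertices and edges. This gives a non-empty set of components of $T\times_\Gamma C$. These components are lines, and by (G3) they cross each edge of $T$ an even number of times in total.

As $\Gamma$ is immersed, $T$ embeds in the universal cover $\widetilde W$ of $W$. So our lines are distinct components of $\widetilde W\times_WS$, and they correspond to distinct cosets in $J/\langle R\rangle$. Their sum is zero as a locally finite $1$-chain modulo~$2$ in $\widetilde W$. Let $T'$ be the Cayley tree of $J$ for a basis containing $R$, and choose a $J$-equivariant map $\widetilde W\to T'$ sending edges to edge paths. This map is proper, so it pushes locally finite chains forward. The image of the line for the coset $g\langle R\rangle$ crosses an edge of $T'$ an odd number of times exactly when that edge lies on the axis of $gRg^{-1}$. Distinct cosets give disjoint axes in $T'$, so the sum is non-zero, a contradiction.

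In both cases $Y$ has no essential vertex.
\end{proof}

\p{A uniform estimate}
The conditions defining a decorated graph are local, so Lemma~\ref{lem:closed} can be made quantitative by linear programming. Duality then lets us allow bad vertices.

\begin{lemma}
\label{lem:uniform}
There are constants $M_1,M_2\geq0$, depending only on $X$ and $R$, such that every decorated graph $Y$ satisfies
\[
\ess(Y)\leq-M_1\kappa(Y)+M_2\bad(Y).
\]
\end{lemma}

\begin{proof}
The \emph{type} of a vertex $v$ consists of $(C_v,B_v,\cA_v)$ together with the labels and directions of the half-edges at $v$. The \emph{profile} of an edge $e$ consists of its label and $(C_e,B_e,\cA_e)$. Only finitely many types and profiles occur in decorated graphs. The type $t$ of a vertex determines the profiles of its half-edges, its curvature $\kappa(t)$, and whether it is good or essential. Put $\ess(t)=1$ if $t$ is essential and $\ess(t)=0$ otherwise.

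For a profile $\epsilon$, let $d_\epsilon(t)$ be the number of outgoing half-edges of $t$ with profile $\epsilon$ minus the number of incoming ones. The sum of $d_\epsilon$ over the vertices of any decorated graph is zero. Consider the cone of non-negative real vectors $(x_t)$, indexed by the good types, such that $\sum_tx_td_\epsilon(t)=0$ for all $\epsilon$. It is a rational polyhedral cone, so it is generated by finitely many integer vectors.

Given one of these generators, take $x_t$ vertices of each type $t$, and pair the outgoing and incoming half-edges of each profile arbitrarily. The result is a decorated graph. Indeed, each defining condition involves only one vertex and its half-edges; in particular, $C$ consists of circles exactly when its vertices have valence two. We apply Lemma~\ref{lem:closed} to each component, and find that this decorated graph has curvature at most $0$, and at most $-1$ if it has an essential vertex. Hence for some $M_1\geq0$ the inequality
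\[
\sum_tx_t\bigl(\ess(t)+M_1\kappa(t)\bigr)\leq0
\]
holds for every generator, and so on the whole cone.

By Farkas' Lemma there are real numbers $y_\epsilon$ such that
\[
\ess(t)+M_1\kappa(t)-\sum_\epsilon y_\epsilon d_\epsilon(t)\leq0
\]
for every good type $t$. Let $M_2\geq0$ be an upper bound for the left-hand side over the bad types. Summing over the vertices of $Y$ gives the result.
\end{proof}

\section{The relative hyperbolicity of one-relator groups}
\label{sec:main}

In this section we construct a complex $K$ on which $G$ acts, and use Lemma~\ref{lem:uniform} to bound the size of certain chains in $K$. This bound is the Principal Lemma, and Theorem~\ref{thm:A} follows from its simplest case.

\p{The coned-off complex}
Let $\Omega_G$ be the Cayley graph of $G$ with respect to $X$. The graph $\Theta_{\Omega_G}$ is a covering of $\Theta$ on which $G$ acts freely, with quotient $\Theta$. So $G$ permutes its sheets transitively, and their stabilisers are the conjugates of $P$. We obtain $K$ from $\Omega_G$ by attaching the cone on each sheet along the projection to $\Omega_G$.

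Thus $K$ has one new vertex for each sheet, one new edge for each vertex of $\Theta_{\Omega_G}$, and one triangle for each edge of $\Theta_{\Omega_G}$. Each triangle has exactly one side in $\Omega_G$, its \emph{base}. The group $G$ acts freely and with finitely many orbits on the edges and on the triangles, and each edge is a side of boundedly many triangles. We write $d$ for the path metric on the $1$-skeleton of $K$.

\begin{thmletter}
\label{thm:A}
Assume that $G=\langle X;R\rangle$ with $\pi(R)=2$. Then the $1$-skeleton of $K$ is fine and hyperbolic. Hence $G$ is hyperbolic relative to $P$.
\end{thmletter}

\subsection{The proof of the Principal Lemma}

All chains have coefficients modulo~$2$ and are identified with sets of cells. They may be infinite. We push chains forward only along finite-to-one maps, and take boundaries of $2$-chains only in complexes where each edge meets finitely many $2$-cells.

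Let $Z$ be a finite, connected, based $2$-complex whose $1$-skeleton $\Gamma$ is a graph over $\Omega$, and whose $2$-cells are attached along morphisms $S\to\Gamma$. Let $H$ be the image of the natural map $\pi_1(Z)\to G$. Let $\widetilde Z$ be the cover corresponding to the kernel of this map, and let $\widetilde\Gamma$ be its $1$-skeleton. The based map $\widetilde\Gamma\to\Omega_G$ is $H$-equivariant and finite-to-one. So a $1$-chain $\xi$ in $\Theta_{\widetilde\Gamma}$ pushes forward to $\Theta_{\Omega_G}$, and we write $[\xi]$ for the corresponding $2$-chain in $K$.

The attaching map of a $2$-cell of $\widetilde Z$, together with $q$, defines a loop $S\to\Theta_{\widetilde\Gamma}$. For a $2$-chain $z$ in $\widetilde Z$ we write $\widehat\partial z$ for the sum of these loops over the cells of $z$. Note that the boundary of $[\widehat\partial z]$ in $K$ is the pushforward of $\partial z$ to $\Omega_G$. We write $b_1$ for the first Betti number.

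\begin{lemma}[Principal Lemma]
\label{lem:principal}
There is a constant $M_0$, depending only on $X$ and $R$, with the following property. Let $Z$ and $H$ be as above, let $z$ be a $2$-chain in $\widetilde Z$, let $\beta_1,\ldots,\beta_k$ be finite edge paths in $\Theta_{\widetilde\Gamma}$, and put
\[
\xi=\widehat\partial z+\beta_1+\cdots+\beta_k.
\]
Suppose that the pushforward of $\xi$ to $\widetilde\Gamma$ lies over a set $\Delta$ of edges of $\Gamma$. Then the triangles of $[\xi]$ lie in at most $M_0(b_1(Z)+k+|\Delta|)$ orbits of $H$.
\end{lemma}

\begin{proof}
Fold $\Gamma$ until it is immersed, and then identify $2$-cells which have the same attaching map. This is surjective on fundamental groups, so it preserves $H$ and does not increase $b_1(Z)$. Pushing $z$, the paths $\beta_i$ and the set $\Delta$ forward preserves the hypothesis and the chain $[\xi]$. We may therefore assume that $\Gamma$ is immersed, and that the $2$-cells of $Z$ correspond to distinct circles in $S_\Gamma$, each of degree one over $S$.

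Let $B$ be the union of the sheets of $\Theta_\Gamma$ which contain the images of the $\beta_i$. Let $C$ be the union of the circles of those $2$-cells which $q$ does not map into $B$. Write $\widetilde B$ and $\widetilde C$ for their preimages over $\widetilde\Gamma$. Then $\xi=q(a)+b$, where $a$ is the union of the circles of $\widetilde C$ whose cells belong to $z$, where $q(a)$ is its pushforward, and where $b$ is a $1$-chain in $\widetilde B$. Our hypothesis reads as follows.
\begin{quote}
$(\ast)$ Every edge of $\widetilde\Gamma$ which does not lie over $\Delta$ has an even number of preimages in $a\sqcup b$.
\end{quote}
Let $E$ be the complex obtained from $\Gamma$ by attaching the cone on each component of $B$ and of $C$. The boundary of every $2$-cell of $Z$ is null-homotopic in $E$, so $b_1(E)\leq b_1(Z)$.

We now perform the following operations for as long as possible.
\begin{enumerate}
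\item If an edge $e\notin\Delta$ has $B_e=\emptyset$ and $|C_e|=1$, delete $e$ and the circle of $C$ which crosses it.
\item If an edge or an isolated vertex $y$ has $B_y=C_y=\emptyset$, delete $y$.
\end{enumerate}
The first operation is a collapse of $E$. The second removes an isolated vertex, or an edge which lies in no $2$-cell. So neither increases $b_1(E)$. Neither changes $B$ or $b$. By $(\ast)$, no lift of a deleted circle belongs to $a$, so neither changes $a$. We keep the same notation for the final objects.

For a vertex or edge $y$ of $\Gamma$, let $\cA_y$ be the set of all fibres $a_{\tilde y}$, where $\tilde y$ ranges over the lifts of $y$. As $a$ is a union of components of $\widetilde C$, this defines a decorated graph $Y=(\Gamma,C,B,\cA)$. The circles of $C$ have degree one and $B$ has at most $k$ components, so
\[
\kappa(Y)\geq\chi(E)-k\geq-b_1(Z)-k.
\]
A vertex which meets no edge of $\Delta$ satisfies (G1) and (G2) because no operation applies, and satisfies (G3) by $(\ast)$. So $\bad(Y)\leq2|\Delta|$, and Lemma~\ref{lem:uniform} gives
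\[
\ess(Y)\leq M_1(b_1(Z)+k)+2M_2|\Delta|.
\]

Finally, suppose that an edge $\tilde e$ of $\widetilde\Gamma$ lies under an edge of $\xi$, and that its image $e$ is not in $\Delta$. By $(\ast)$ it lies under at least two edges of $\xi$. These have distinct initial vertices, as $\Theta$ is immersed, and so $v=\iota(e)$ is mixed. If $B_v=\emptyset$ then these edges come from $a$, and $\cA_v$ has a non-empty member. Hence $v$ is essential. It follows that the edges of $\xi$ lie over at most $N(|\Delta|+\ess(Y))$ edges of $\Theta_\Gamma$, where $N$ is the number of edges of $\Theta$. The lifts of one edge of $\Theta_\Gamma$ form a single $H$-orbit, and the lemma follows.
\end{proof}

\subsection{Fillings and galleries}

Let $H$ be a finitely generated subgroup of $G$. Choose a finite, connected, based graph $\Gamma_H$ over $\Omega$ whose fundamental group has image $H$ in $G$. Let $\Lambda\subseteq\Omega_G$ be the union of the paths starting at $1$ which read the labels of paths starting at the base point of $\Gamma_H$. Then $\Lambda$ is connected and $H$-invariant, it contains $H$, and $H\backslash\Lambda$ is finite. If $H$ is trivial we take $\Gamma_H$ and $\Lambda$ to be single vertices.

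\begin{lemma}
\label{lem:fill}
There is a constant $M$, depending on $\Gamma_H$, with the following property. For every edge path $\beta$ in $K$ with endpoints in $H$ there is a finite $2$-chain $\zeta$ such that $\partial\zeta+\beta$ is contained in $\Lambda$, and the triangles of $\zeta$ lie in at most $M(|\beta|+1)$ orbits of $H$.
\end{lemma}

\begin{proof}
We may assume that $\beta$ runs from $1$ to $h\in H$. Each passage of $\beta$ through a cone vertex uses two cone edges, which correspond to two vertices of one sheet. Join these by a path $\beta_i$ in the sheet. There are $k\leq|\beta|$ such paths. Replacing each passage by the projection of $\beta_i$ gives a path $\beta'$ in $\Omega_G$, and $\partial[\beta_1+\cdots+\beta_k]=\beta+\beta'$.

Let $\alpha$ be a path in $\Lambda$ from $1$ to $h$ which reads a based loop of $\Gamma_H$, and let $D$ be a van Kampen diagram for $\beta'\alpha^{-1}$. Form $Z$ from the wedge $\Gamma_H\vee D$ by folding the two copies of $\alpha$ together. Then $\pi_1(Z)$ is a quotient of $\pi_1(\Gamma_H)$, and its image in $G$ is $H$.

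Lift $D$ to $\widetilde Z$ at the base point, and let $z$ be the image of the sum of its $2$-cells. The paths $\beta_i$ lift to $\Theta_{\widetilde\Gamma}$ along the boundary of $D$. The pushforward of $\xi=\widehat\partial z+\beta_1+\cdots+\beta_k$ to $\widetilde\Gamma$ lies over the image of $\Gamma_H$ together with at most $|\beta|$ further edges. The finite chain $\zeta=[\xi]$ has boundary $\alpha+\beta$, and the Principal Lemma gives the required bound.
\end{proof}

A \emph{gallery} is a finite sequence of triangles in which consecutive terms share a side. It \emph{joins} each side of its first triangle to each side of its last. Let $f$ be an integer-valued function on the vertices of $K$ which changes by at most one along each edge. An edge or triangle has \emph{level $j$} if the set of values of $f$ on its vertices is $\{j,j+1\}$.

\begin{lemma}
\label{lem:track}
Assume that $\zeta$ is a finite $2$-chain in $K$. Then every edge of level $j$ in $\partial\zeta$ is joined to a different edge of level $j$ in $\partial\zeta$ by a gallery of distinct triangles of $\zeta$, all of level $j$.
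\end{lemma}

\begin{proof}
A triangle of level $j$ has exactly two sides of level $j$, counted with multiplicity, and other triangles have none. Form a finite graph with an edge for each triangle of level $j$ in $\zeta$, whose endpoints are these two sides. Its vertices of odd valence are the edges of level $j$ in $\partial\zeta$, and each component contains an even number of them.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:A}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:fill} with $H$ trivial, every closed edge path of length $\ell$ in $K$ bounds a $2$-chain with at most $M(\ell+1)$ triangles.

We first prove fineness. Let $\gamma$ be a circuit of length $\ell$ and let $\zeta$ be such a chain. Divide $\zeta$ into maximal subsets which are connected by galleries. No two of these subsets share a side, so the boundary of each is a cycle contained in $\gamma$. As $\gamma$ is a circuit, one of them has boundary $\gamma$. Hence any two edges of $\gamma$ are joined by a gallery of at most $M(\ell+1)$ triangles. Each edge is a side of finitely many triangles, so each edge lies in finitely many circuits of length $\ell$.

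We now prove hyperbolicity. Let $\beta$ be a geodesic starting at a vertex $x$, and let $\alpha$ be an edge path of length $\ell$ with the same endpoints. Then $\alpha+\beta$ bounds a chain $\zeta$ with at most $M(2\ell+1)$ triangles. Define levels using $f=d(x,\cdot)$, so that the edges of $\beta$ have distinct levels. By Lemma~\ref{lem:track}, each edge $e$ of $\beta$ either lies in $\alpha$ or is joined to an edge of $\alpha$ by a gallery in $\zeta$ of the same level as $e$. So $\zeta$ has at least $d(e,\alpha)$ triangles of this level.

Suppose that a vertex $p$ of $\beta$ is at distance $r$ from $\alpha$. The $r$ edges of $\beta$ which follow $p$ are at distance at least $r-1,r-2,\ldots,0$ from $\alpha$. Therefore
\[
\tfrac12r(r-1)\leq M(2\ell+1),
\]
and the $1$-skeleton of $K$ is hyperbolic by Proposition~\ref{prop:bonk}. The remaining conditions for relative hyperbolicity hold by the construction of $K$.
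\end{proof}

\section{The subgroups of one-relator groups}
\label{sec:subgroups}

In this section we prove Theorem~\ref{thm:B} and then derive some consequences of the two theorems.

\begin{thmletter}
\label{thm:B}
Assume that $G=\langle X;R\rangle$ with $\pi(R)=2$. Then every finitely generated subgroup $H$ of $G$ is quasiconvex relative to $P$.
\end{thmletter}

Fix $H$, and let $\Gamma_H$ and $\Lambda$ be as in Section~\ref{sec:main}. Lemma~\ref{lem:displacement} shows that non-trivial elements of $H$ have large displacement far from $H$. Lemma~\ref{lem:projection} uses this to show that nearest-point projection to $H$ is coarsely Lipschitz. We write $|g|$ for the word length of $g\in G$ with respect to $X$.

\begin{lemma}
\label{lem:displacement}
There is a constant $M$ such that $d(g,H)\leq M(|g^{-1}hg|+1)$ for all $g\in G$ and all non-trivial $h\in H$.
\end{lemma}

\begin{proof}
In $\Omega_G$ choose a path $\omega$ from $1$ to $g$, a path $\lambda$ of length $|g^{-1}hg|$ from $g$ to $hg$, and a path $\alpha$ from $1$ to $h$ which reads a based loop of $\Gamma_H$. Let $D$ be a van Kampen diagram for $\omega\lambda(h\omega)^{-1}\alpha^{-1}$. Form $Z$ from $\Gamma_H\vee D$ by folding together the two copies of $\alpha$, and then the two copies of $\omega$. Again $\pi_1(Z)$ is a quotient of $\pi_1(\Gamma_H)$, with image $H$.

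Lifting $D$ gives a finite chain $z_0$ in $\widetilde Z$ with boundary $\omega+\lambda+h\omega+\alpha$. As $h$ has infinite order, $z=\sum_{i\in\mathbb Z}h^iz_0$ is a well-defined infinite chain. The translates of $\omega$ cancel in $\partial z$, so $\partial z$ lies over the images of $\lambda$ and $\Gamma_H$. Put $\zeta=[\widehat\partial z]$. Then
\[
\partial\zeta=\sum_ih^i\lambda+\sum_ih^i\alpha.
\]
By the Principal Lemma with $k=0$, the number of $H$-orbits of triangles meeting $\zeta$ is at most a constant multiple of $|\lambda|+1$.

Let $U$ be the union of the closed triangles of $\zeta$ and the two connected graphs $\bigcup_ih^i\lambda$ and $\bigcup_ih^i\alpha$. It is $h$-invariant, and $\langle h\rangle\backslash U$ is finite. We claim that the two graphs lie in the same component of $U$. Suppose that they lie in distinct components $U_1$ and $U_2$, which are then $h$-invariant. The part of $\zeta$ in $U_1$ has boundary $\sum_ih^i\lambda$, so the loop defined by $\lambda$ in $\langle h\rangle\backslash U_1$ is a boundary modulo~$2$. If $\langle h\rangle$ acted freely on $U_1$ then this loop would map to a generator of the infinite cyclic deck group, which is impossible. So a non-trivial power of $h$ fixes a vertex of $U_1$. The same holds for $U_2$. Hence two distinct vertices have stabilisers with infinite intersection. This contradicts Theorem~\ref{thm:A} and proves the claim.

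Thus the images of $g$ and $1$ in $H\backslash K$ are joined by a path in the image of $U$. The number of edges in this image is at most a constant multiple of $|\lambda|+1$, and the result follows.
\end{proof}

From now on $M$ is a positive integer for which Lemmas~\ref{lem:fill} and~\ref{lem:displacement} both hold. For each vertex $v$ of $K$ choose an element $p(v)\in H$ nearest to $v$.

\begin{lemma}
\label{lem:projection}
There is a constant $L$ such that $d(p(u),p(v))\leq L$ whenever $u$ and $v$ are adjacent vertices of $K$.
\end{lemma}

\begin{proof}
Define levels using the $H$-invariant function $f=d(\cdot,H)$, and let $f_0$ be the maximum of $f$ on $\Lambda$. Put $c=12M$, and choose $t_0$ with
\[
t_0/3>\max\{f_0,\;M(c+2)\}.
\]
Let $\gamma$ and $\gamma'$ be geodesics from $p(u)$ to $u$ and from $p(v)$ to $v$. Then $f(\gamma(t))=f(\gamma'(t))=t$ wherever these are defined. Call an integer $t\geq0$ \emph{close} if $\gamma(t)$ and $\gamma'(t)$ are defined and at distance at most $c$. The integer $\min\{f(u),f(v)\}$ is close. We shall show that below any close $t\geq t_0$ there is another close integer. Some $t<t_0$ is then close, and we can take $L=2t_0+c$.

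So let $t\geq t_0$ be close. Let $\beta$ follow $\gamma$ to $\gamma(t)$, cross to $\gamma'(t)$ by a geodesic, and return along $\gamma'$. Then $|\beta|+1\leq3t$, so the chain $\zeta$ given by Lemma~\ref{lem:fill} meets at most $3Mt$ orbits of triangles. There are at least $t/4$ integers $j$ with $t/3\leq j<2t/3$, and levels are $H$-invariant. Hence for one such $j$ the triangles of level $j$ in $\zeta$ lie in at most $c$ orbits.

By the choice of $t_0$, the only edges of level $j$ in $\beta\cup\Lambda$ are an edge $e$ of $\gamma$ and an edge $e'$ of $\gamma'$. If $e=e'$ then $j$ is close. Otherwise, by Lemma~\ref{lem:track}, they are joined by a gallery of distinct triangles of level $j$ in $\zeta$. If this gallery has at most $c$ triangles then again $j$ is close.

Suppose that it has more. Then its first $c+1$ triangles include $\sigma$ and $h\sigma$ for some triangle $\sigma$ and some non-trivial $h\in H$. Let $g\in G$ be a vertex of the base of $\sigma$. The bases of consecutive triangles in a gallery have a common vertex, so $|g^{-1}hg|\leq c+1$. Lemma~\ref{lem:displacement} gives $f(g)\leq M(c+2)<t/3$, while $f(g)\geq j\geq t/3$. This contradiction completes the proof.
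\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Lambda'$ be the union of $\Lambda$ and all geodesics in $K$ of length at most $L$ with endpoints in $H$. This graph is connected and $H$-invariant.

We show that $H\backslash\Lambda'$ is finite. Let $\beta$ be one of these geodesics, let $\zeta$ be given by Lemma~\ref{lem:fill}, and define levels using the distance from the initial vertex of $\beta$. By Lemma~\ref{lem:track}, every edge $e$ of $\beta$ outside $\Lambda$ is joined to an edge of $\Lambda$ by a gallery in $\zeta$. So in $H\backslash K$ the image of $e$ is joined to an edge of the finite graph $H\backslash\Lambda$ by a gallery of at most $M(L+1)$ triangles. Each edge of $H\backslash K$ is a side of finitely many triangles, so there are finitely many possibilities for the image of $e$.

Now let $h,h'\in H$, and apply $p$ to the vertices of a geodesic from $h$ to $h'$. By Lemma~\ref{lem:projection} this yields a path in $\Lambda'$ from $h$ to $h'$ of length at most $L\,d(h,h')$. Every vertex of $\Lambda'$ is within bounded distance of $H$ in $\Lambda'$, so $\Lambda'$ is quasi-isometrically embedded, as required.
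\end{proof}

\p{Consequences}
A group has the \emph{Howson property} if the intersection of any two finitely generated subgroups is finitely generated. The last part of the next corollary is an analogue of the main theorem of \cite{Log16}, with $P$ in the role of the torsion.

\begin{corollary}
\label{cor:consequences}
Assume that $G=\langle X;R\rangle$ with $\pi(R)=2$.
\begin{enumerate}
\item The subgroup $P$ is malnormal, and its conjugacy class does not depend on the choice of one-relator presentation of $G$.
\item Let $H\leq G$ be finitely generated. The non-trivial subgroups $H\cap gPg^{-1}$ are finitely generated and fall into finitely many $H$-conjugacy classes, and $H$ is hyperbolic relative to them.
\item The group $G$ has the Howson property if and only if $P$ does.
\item Suppose that $G$ splits as a finite graph of groups with cyclic edge groups, and that $P$ is conjugate into a vertex group. Then exactly one vertex group contains a conjugate of $P$, and the other vertex groups are hyperbolic.
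\end{enumerate}
\end{corollary}

\begin{proof}
(1) The stabilisers of distinct vertices of $K$ have finite intersection and $G$ is torsion-free, so $P$ is malnormal. The primitivity rank is an invariant of $G$ \cite[Remark~1.7]{LW22}, so any other one-relator presentation has a peripheral subgroup $P'$. By Proposition~\ref{prop:Q} there are $g,h\in G$ with $P\leq gP'g^{-1}\leq hPh^{-1}$. Malnormality gives $h\in P$, and so $P=gP'g^{-1}$.

(2) A relatively quasiconvex subgroup has finitely many conjugacy classes of infinite intersections with conjugates of $P$, and is hyperbolic relative to them \cite[Theorem~9.1]{Hru10}. The peripheral subgroups of a finitely generated relatively hyperbolic group are finitely generated \cite{Osi06}. So this part follows from Theorem~\ref{thm:B}.

(3) The Howson property passes to subgroups. Conversely, suppose that $P$ has it, and let $H_1,H_2\leq G$ be finitely generated. Their intersection is relatively quasiconvex \cite[Theorem~1.2]{Hru10}, so it is generated by a finite set together with finitely many subgroups $H_1\cap H_2\cap gPg^{-1}$. These subgroups are finitely generated, by (2) and the assumption on $P$.

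(4) As $P$ is not cyclic it fixes exactly one vertex of the Bass--Serre tree. Let $v$ be a vertex outside the orbit of this one. Its stabiliser $G_v$ is finitely generated, since $G$ and the edge groups are. Each subgroup $G_v\cap gPg^{-1}$ fixes two vertices, so it fixes an edge and is cyclic. By (2), $G_v$ is hyperbolic relative to cyclic subgroups, and so is hyperbolic \cite{Osi06}.
\end{proof}

\section{Some examples of peripheral subgroups}
\label{sec:examples}

We close with two families of examples. The first shows that $P$ can be prescribed, and that the relator can involve a further generator in a complicated way.

\begin{example}
Let $V(x,y)$ be a non-trivial word which is neither primitive nor a proper power. Let $u$ and $v$ be any elements of the normal closure of $c$ in $F(a,b,c)$, and put
\[
G=\langle a,b,c;\,V(au,bv)\rangle.
\]
Killing $c$ maps $\langle au,bv\rangle$ isomorphically onto $F(a,b)$. Free groups of finite rank are Hopfian, so the same is true of any rank-two subgroup containing $\langle au,bv\rangle$. Hence no such subgroup is larger. The relator is not a proper power, as its image $V(a,b)$ is not. So it has primitivity rank two, with $Q=\langle au,bv\rangle$. By Theorem~\ref{thm:A}, the group $G$ is hyperbolic relative to $P\cong\langle x,y;V\rangle$.
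\end{example}

For instance, take $V=(y^{-1}xy)^{-1}x(y^{-1}xy)x^{-2}$. Then $P$ is non-cyclic but all its finite quotients are cyclic \cite{Bau69}. So $G$ is neither hyperbolic nor residually finite, and no finite-index subgroup of $G$ is a mapping torus of a free group.

\begin{example}
Let $u,v\in F$ generate a subgroup which is maximal among the subgroups of rank two, and let $G=\langle X;[u,v]\rangle$. The relator is not a proper power in $\langle u,v\rangle$. Nor is it a proper power in $F$, because adjoining a root to a subgroup of a free group does not increase its rank. So $Q=\langle u,v\rangle$ and $P\cong\mathbb Z^2$. By Theorem~\ref{thm:A}, the torsion-free group $G$ is hyperbolic relative to $\mathbb Z^2$. Hence the algorithm of Dahmani and Groves \cite{DG08} solves the isomorphism problem for these one-relator groups. By Corollary~\ref{cor:consequences} they all have the Howson property.
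\end{example}

\begin{thebibliography}{MPW11}

\bibitem[Bau69]{Bau69}
G.~Baumslag, \emph{A non-cyclic one-relator group all of whose finite quotients are cyclic}, J. Austral. Math. Soc. \textbf{10} (1969).

\bibitem[Bon96]{Bon96}
M.~Bonk, \emph{Quasi-geodesic segments and Gromov hyperbolic spaces}, Geom. Dedicata \textbf{62} (1996).

\bibitem[Bow12]{Bow12}
B.~H.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).

\bibitem[DG08]{DG08}
F.~Dahmani and D.~Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{107} (2008).

\bibitem[Ger96]{Ger96}
S.~M.~Gersten, \emph{Subgroups of word hyperbolic groups in dimension $2$}, J. London Math. Soc. \textbf{54} (1996).

\bibitem[Hru10]{Hru10}
G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010).

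\bibitem[KK21]{KK21}
D.~Kielak and P.~Kropholler, \emph{Isoperimetric inequalities for Poincar\'e duality groups}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem[KMS60]{KMS60}
A.~Karrass, W.~Magnus and D.~Solitar, \emph{Elements of finite order in groups with a single defining relation}, Comm. Pure Appl. Math. \textbf{13} (1960).

\bibitem[Lin24]{Lin24}
M.~Linton, \emph{Hyperbolic one-relator groups}, Canad. J. Math., published online 2024.

\bibitem[Lin25a]{Lin25a}
M.~Linton, \emph{One-relator hierarchies}, Duke Math. J. \textbf{174} (2025).

\bibitem[Lin25b]{Lin25b}
M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[Log16]{Log16}
A.~D.~Logan, \emph{The JSJ-decompositions of one-relator groups with torsion}, Geom. Dedicata \textbf{180} (2016).

\bibitem[LW22]{LW22}
L.~Louder and H.~Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. \textbf{171} (2022); arXiv:1803.02671.

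\bibitem[LW24]{LW24}
L.~Louder and H.~Wilton, \emph{Uniform negative immersions and the coherence of one-relator groups}, Invent. Math. \textbf{236} (2024).

\bibitem[MP16]{MP16}
E.~Mart\'inez-Pedroza, \emph{A note on fine graphs and homological isoperimetric inequalities}, Canad. Math. Bull. \textbf{59} (2016).

\bibitem[MPW11]{MPW11}
E.~Mart\'inez-Pedroza and D.~T.~Wise, \emph{Relative quasiconvexity using fine hyperbolic graphs}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem[New68]{New68}
B.~B.~Newman, \emph{Some results on one-relator groups}, Bull. Amer. Math. Soc. \textbf{74} (1968).

\bibitem[OAI26]{OAI26}
OpenAI, \emph{Baumslag--Solitar-free one-relator groups are hyperbolic}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[Osi06]{Osi06}
D.~V.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006).

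\bibitem[Pud14]{Pud14}
D.~Puder, \emph{Primitive words, free factors and measure preservation}, Israel J. Math. \textbf{201} (2014).

\bibitem[Sta83]{Sta83}
J.~R.~Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983).

\end{thebibliography}

\end{document}
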